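\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}{Remark}[section]
\newtheorem{assumption}{Hypothesis}[section]
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\supp}{\operatorname{supp}}

\title[The threshold for unconditional well-posedness of fKdV]{The sharp dispersion threshold for $L^2(\R)$-unconditional well-posedness of fractional KdV equations}
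\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fractional KdV equation; Benjamin--Ono equation; unconditional uniqueness; convex integration}
\subjclass[2020]{35Q53; 35A02}

\begin{document}

\begin{abstract}
We prove that the fractional KdV equation
$$\pa_t u-D_x^\al\pa_x u+\tfrac12\pa_x(u^2)=0,\qquad \al>0,$$
is unconditionally well-posed in $L^2(\R)$ if and only if $\al\ge\frac54$. The positive part was known for $\frac{55}{38}<\al\le2$. For $0<\al<\frac54$, and in particular for the Benjamin--Ono equation, every datum in $H^2(\R)$ gives rise to infinitely many solutions in $C([0,T];L^2(\R))$. Uniqueness follows from a self-improving estimate in a space of Bourgain type, together with an endpoint maximal inequality when $\al=\frac54$. Non-uniqueness is obtained by convex integration.
\end{abstract}

\maketitle

\section{Introduction}

We study the real-valued solutions of
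\begin{equation}\label{eq}
\begin{cases}
\pa_t u+Lu+\frac12\pa_x(u^2)=0,\quad (t,x)\in\R\times\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $L$ is an operator of order $\al+1$, $\al>0$, in the class considered in \cite{MZ}.

\begin{assumption}\label{Hy}
The symbol of $L$ is $-ip(\xi)$, with $p\in C^1(\R)\cap C^2(\R\setminus\{0\})$ real and odd. For all large $\xi>0$ one has $p'(\xi)\sim\xi^\al$ and $p''(\xi)\sim\xi^{\al-1}$.
\end{assumption}

We call $p(\xi)=\xi|\xi|^\al$, that is $L=-D_x^\al\pa_x$, the \emph{model case}. It gives the KdV equation for $\al=2$ and the Benjamin--Ono (BO) equation for $\al=1$. By a solution on a time interval $I$ we mean a function in $L^\infty_{loc}(I;L^2)$ which solves the equation in the sense of distributions. We always take its weakly continuous representative. Unconditional uniqueness, a notion due to Kato \cite{Ka95}, is the assertion that such a solution is determined by its initial value.

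For KdV this was proved by Zhou \cite{Zh} on the line and by Babin, Ilyin and Titi \cite{BIT} on the torus. In the model case, the flow of smooth solutions extends continuously to $L^2(\R)$ for $\al=1$ (see \cite{IK}) and for $1<\al<2$ (see \cite{HIKK}). There are also results below $L^2$, see \cite{KLV,AL}. These results do not assert uniqueness in $L^\infty_TL^2$. For BO, Mosincat and Pilod \cite{MP} obtained unconditional uniqueness in $H^s(\R)$ for $s>3-\sqrt{33/4}$, and the range $s>\frac1{10}$ is announced in \cite{MZ}. The closest work to ours is that of Molinet and Zhu \cite{MZ}, who proved unconditional global well-posedness in $L^2(\R)$ under Hypothesis \ref{Hy} for $\frac{55}{38}<\al\le2$.

In the opposite direction, Christ \cite{Ch} and Gismondi, Ma, Pathak and Radu \cite{GMPR} constructed non-unique periodic solutions to equations of KdV type. For a quadratic nonlinearity these solutions lie below $L^2$, and $u^2$ has to be given a generalized meaning.

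We determine the exact range of $\al$ in the model case: \emph{unconditional well-posedness in $L^2(\R)$ holds if and only if $\al\ge\frac54$.} This is the content of the next two theorems.

\begin{theo}\label{th1}
Assume either that Hypothesis \ref{Hy} holds with $\al>\frac54$, or that $L=-D_x^{5/4}\pa_x$. For every $u_0\in L^2(\R)$, \eqref{eq} has a solution $u\in C(\R;L^2)$. Every solution with datum $u_0$ on an interval containing $0$ is a restriction of $u$. Moreover $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$, and $u_0\mapsto u$ is continuous from $L^2$ to $C([-T,T];L^2)$ for every $T>0$.
\end{theo}

\begin{theo}\label{th2}
Let $L=-D_x^\al\pa_x$ with $0<\al<\frac54$. For every $u_0\in H^2(\R)$ there is $T>0$ such that \eqref{eq} has infinitely many solutions in $C([0,T];L^2(\R))$.
\end{theo}

\begin{rema}
In particular, BO has nonzero solutions in $C([0,T];L^2(\R))$ which vanish at $t=0$. Their square belongs to $C([0,T];L^1)$, so the equation holds in the usual sense.
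\end{rema}

\begin{rema}
The case $\al=\frac54$, and only this case, uses a weighted restriction theorem from a preprint of Wu \cite{Wu}, stated below as Theorem \ref{thWu}. We do not treat general symbols when $\al\le\frac54$.
\end{rema}

We now describe the proofs. As observed in \cite{MZ}, the bound $u^2\in L^\infty_tL^1_x$ makes the frequency $N$ part of a solution behave like a free wave during a time $N^{-(5-\al)/3}$. In that time the wave travels a distance $N^{(4\al-5)/3}$.

When $\al>\frac54$ this distance is large, so the interactions of two high frequencies which produce a low one can be summed. We show that the time regularity of $e^{tL}u$ then improves itself by a fixed power of $N$, and we iterate. As in Molinet--Vento \cite{MV}, the trilinear terms are estimated by locating a factor with high modulation. The transport by very low frequencies is handled by a local smoothing argument of Kato's type \cite{Ka83}. The difference of two solutions is measured in $\dot H^{-1/2}$, a regularity already used for the linearized BO equation in \cite{IT}. At this regularity the transport terms cancel exactly. When $\al=\frac54$ the first sum is borderline. To make it converge we prove that a single source in $L^\infty_tL^1_x$ cannot act efficiently on many dyadic frequencies at once.

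When $\al<\frac54$ the distance is small. Wave packets can then be created and destroyed inside a bounded region, at a cost that is negligible in $L^1$. We use such packets in a convex integration scheme, in the line of \cite{DS}. The ideas of concentrating the building blocks and of adding a temporal corrector come from Buckmaster and Vicol \cite{BV}. There is no pressure here, so the defect has to stay positive. We ensure this by adding a positive envelope that travels with the packets.

\medskip
\noindent{\bf Plan of the paper:} Section \ref{S2} fixes the notation and the norms, and Section \ref{S3} contains the multilinear and local smoothing estimates. The self-improving estimate is proved in Section \ref{S4} and applied to differences in Section \ref{S5}. Theorem \ref{th1} is deduced in Section \ref{S6}. Section \ref{S7}, which can be read independently, proves Theorem \ref{th2}. The Appendix contains the maximal inequality needed for $\al=\frac54$.

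\section{Notation, Function spaces and Basic estimates}\label{S2}

\subsection{Notation}
In Sections \ref{S2}--\ref{S6}, $L$ is as in Theorem \ref{th1} and $I=[0,T]$ with $0<T\le1$. Functions on $I\times\R$ are extended by zero. Implicit constants may depend on $p$ and on bounds for the $L^\infty_IL^2$ norms of the solutions, but not on $T$. We write $N^{a+}$ for $N^{a+\ep}$ with $\ep>0$ arbitrarily small, $\|\cdot\|_q$ for the norm of $L^q(\R^2)$, and $\jb x=(1+x^2)^{1/2}$.

Fix an even $\eta\in C_c^\infty(]-2,2[)$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. For $N\in2^\Z$, $P_{\le N}$ is the multiplier $\eta(\xi/N)$, $P_N=P_{\le N}-P_{\le N/2}$, and $v_N=P_Nv$. A function \emph{has frequency $N$} if its spatial spectrum lies in $\{|\xi|\sim N\}$. For $R>0$, $Q_{\le R}$ is the multiplier $\eta((\tau-p(\xi))/R)$, and $Q_{>R}=1-Q_{\le R}$.

\subsection{Function spaces}
Put $v^\sharp(t)=e^{tL}v(t)$ and $\om(v,h)=\|v^\sharp(\cdot+h)-v^\sharp\|_2$. We use the norms
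\begin{gather*}
E(v)=\|v\|_{L^\infty_tL^2_x}+\|v\|_2,\qquad X(v)=E(v)+\sup_{h>0}h^{-\frac12}\om(v,h),\\
X'(g)=\sup_{X(\varphi)\le1}\Big|\iint g\varphi\,dx\,dt\Big| .
\end{gather*}
Thus $X$ is the norm of $L^\infty_tL^2_x\cap X^{0,\frac12,\infty}$, and $X'(g)\le\|g\|_2$. Bounded Fourier multipliers in $x$ act boundedly for $E$, $\om(\cdot,h)$ and $X$. So does $Q_{\le R}$, uniformly in $R$, because it convolves $v^\sharp$ in time with an $L^1$-normalized kernel. For the same reason,
\begin{equation}\label{high}
\|Q_{>R}v\|_2\lesssim\int R|\hat\eta(Rh)|\,\om(v,|h|)\,dh\lesssim R^{-\frac12}X(v).
\end{equation}

\subsection{Preliminary lemmas}
If $\xi_1+\xi_2+\xi_3=0$ and $\max|\xi_j|\gg1$, then by \cite[Lemma 2.1]{MV}
\begin{equation}\label{res}
|p(\xi_1)+p(\xi_2)+p(\xi_3)|\sim\min|\xi_j|\,(\max|\xi_j|)^\al .
\end{equation}
Van der Corput's lemma gives, for $N\gg1$,
\begin{equation}\label{disp}
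\|e^{tL}P_N^2\|_{L^1\to L^\infty}\lesssim(N^{\al-1}|t|)^{-\frac12}.
\end{equation}

\begin{lemm}\label{duh}
Let $v\in C(I;L^2)$ satisfy $(\pa_t+L)v=f+g$ on $I$, with $f,g\in L^2(I\times\R)$. Then
\begin{align}
X(v)&\lesssim E(v)+X'(g)+\big(E(v)\|f\|_2\big)^{\frac12},\label{duh1}\\
\|Q_{>R}v\|_2&\lesssim R^{-\frac12}\big(E(v)+X'(g)\big)+R^{-1}\|f\|_2.\label{duh2}
\end{align}
\end{lemm}
\begin{proof}
Taking into account the jumps at $0$ and $T$, we have
\begin{equation}\label{incr}
\om(v,h)\lesssim h^{\frac12}E(v)+\Big\|\int_t^{t+h}(f+g)^\sharp(t')\,dt'\Big\|_2 .
\end{equation}
Let $h\le1$ and $\|G\|_2=1$, and define $\varphi$ by $\varphi^\sharp(t)=h^{-1/2}\int_{t-h}^tG$. Then $E(\varphi)\le2$ and $\om(\varphi,k)\le2\min(h^{1/2},kh^{-1/2})\le2k^{1/2}$. By duality,
$$\om(v,h)\lesssim h^{\frac12}\big(E(v)+X'(g)\big)+h\|f\|_2 .$$
We also have $\om(v,h)\le2E(v)$, so the last bound holds for $h>1$ too. These two bounds and \eqref{high} give the result.
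\end{proof}

\section{Multilinear and local smoothing estimates}\label{S3}

\subsection{Bilinear and trilinear estimates}
We abbreviate $E_j=E(v_j)$ and $X_j=X(v_j)$. It is important that each term in \eqref{bil} contains only one factor $X_j$.

\begin{lemm}\label{lbil}
Let $v_2$ have frequency $N\gg1$ and let the spectrum of $v_1$ lie in $\{|\xi|\ll N\}$. Then
\begin{align}
\|v_1v_2\|_2&\lesssim N^{-\frac\al2}\log N\,(X_1E_2+E_1X_2),\label{bil}\\
\|v_2\|_4&\lesssim N^{-\frac1{32}}X_2^{\frac14}E_2^{\frac34}.\label{L4}
\end{align}
Suppose in addition that $E_2\lesssim1$ and that, for some $d\ge0$,
\begin{equation}\label{star}
\om(v_2,h)\lesssim h^{\frac12}+d\min(1,hN^\al)^{\frac23}\quad\text{for all }h>0.
\end{equation}
Then $\|v_1v_2\|_2\lesssim(d+N^{-1/2})X_1$.
\end{lemm}
\begin{proof}
Let $V(t,x_1,x_2)=v_1^\sharp(t,x_1)v_2^\sharp(t,x_2)$. Write $V=\sum_{R\ge1}V_R$ for its inhomogeneous dyadic decomposition in the time frequency. Then $\|V_R\|_{L^2}\lesssim E_1E_2$ and
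$$\|V(\cdot+h)-V\|_{L^2}\le\om(v_1,h)E_2+E_1\om(v_2,h).$$
Hence $\|V_R\|_{L^2}\lesssim R^{-1/2}(X_1E_2+E_1X_2)$. The space-time Fourier transform of $v_1v_2$ is a constant times
$$\sum_R\int\widehat{V_R}\big(\tau-p(\xi_1)-p(\xi-\xi_1),\xi_1,\xi-\xi_1\big)\,d\xi_1 .$$
On the support, $|p'(\xi_1)-p'(\xi-\xi_1)|\gtrsim N^\al$. So $\xi_1$ ranges over a set of measure $\lesssim\min(RN^{-\al},N)$, and Cauchy--Schwarz gives
$$\|v_1v_2\|_2\lesssim\sum_R\min(RN^{-\al},N)^{\frac12}\|V_R\|_{L^2}.$$
This proves \eqref{bil}. Under \eqref{star} we have $\|V_R\|_{L^2}\lesssim X_1\big(R^{-1/2}+d\min(1,N^\al/R)^{2/3}\big)$, which gives the last assertion.

For \eqref{L4} we may assume that the spectrum of $v_2$ lies in a half-line, and we apply the same argument to $v_2^2$. Now $|p''(\xi_1)+p''(\xi-\xi_1)|\gtrsim N^{1/4}$, so the measure is $\lesssim(RN^{-1/4})^{1/2}$. Therefore
\[\|v_2^2\|_2\lesssim N^{-\frac1{16}}\sum_RR^{\frac14}\min(E_2^2,R^{-\frac12}X_2E_2)\lesssim N^{-\frac1{16}}X_2^{\frac12}E_2^{\frac32}.\qedhere\]
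\end{proof}

\begin{lemm}\label{ltri}
Let $v_2,v_3$ have frequency $N\gg1$ and let $v_1$ have frequency $K\lesssim N$. Put $R=cKN^\al$ with $c>0$ small, and
$$J=\Big|\iint v_1v_2v_3\Big|,\qquad H_j=\|Q_{>R}v_j\|_2,\qquad S_j=N^{-\frac1{32}}X_j^{\frac14}E_j^{\frac34}.$$
Then $H_j\lesssim K^{-1/2}N^{-5/8}X_j$. If $K\sim N$,
\begin{equation}\label{tri1}
J\lesssim H_1S_2S_3+S_1H_2S_3+S_1S_2H_3 .
\end{equation}
If $K\ll N$,
\begin{equation}\label{tri2}
J\lesssim H_1S_2S_3+K^{-\frac12}N^{-\frac54+}(X_1X_2E_3+X_1E_2X_3+E_1X_2X_3).
\end{equation}
If moreover $E_2,E_3\lesssim1$ and both $v_2,v_3$ satisfy \eqref{star}, the last term of \eqref{tri2} can be replaced by $K^{-1/2}(d+N^{-1/2})^2X_1$.
\end{lemm}
\begin{proof}
The bound on $H_j$ is \eqref{high}. Let $l_j=Q_{\le R}v_j$ and $h_j=v_j-l_j$. By \eqref{res}, $\iint l_1l_2l_3=0$, so
$$\iint v_1v_2v_3=\iint h_1v_2v_3+\iint l_1h_2v_3+\iint l_1l_2h_3 .$$
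We put $h_j$ in $L^2$. In the first term, and in all three if $K\sim N$, the other factors are estimated by \eqref{L4}. If $K\ll N$, we apply \eqref{bil} to $l_1v_3$ and $l_1l_2$. For the last assertion we use instead the end of Lemma \ref{lbil}, and note that \eqref{star} gives $H_2+H_3\lesssim K^{-1/2}(d+N^{-\al/2})$.
\end{proof}

If one of the three factors vanishes outside $I$, Bernstein's inequality also gives, for all $K\lesssim N$,
\begin{equation}\label{bern}
J\lesssim TK^{\frac12}E_1E_2E_3 .
\end{equation}

\subsection{Local smoothing in the presence of transport}
\begin{lemm}\label{lsm}
Let $b$ be real, with spectrum in $[-2,2]$ and $\|b\|_{L^\infty_IL^2}+\|\pa_tb\|_{L^\infty_IL^2}\lesssim1$. Let $W\in C(I;L^2)$ be real, have frequency $N\gg1$, and solve $(\pa_t+L+b\pa_x)W=g$ on $I$, with $g\in L^2(I\times\R)$. If $\de\sim N^{-3/8}$ is dyadic, then
$$\|(P_{\le\de}b)W\|_2^2\lesssim N^{-\frac54}\Big(E(W)^2+X'(g)\big(X(W)+N^{\frac7{16}}E(W)\big)\Big).$$
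\end{lemm}
\begin{proof}
The function $m(x)=\sup_{t\in I}|b(t,x)|$ satisfies $\|m\|_{L^2}\lesssim1$. Choose an integrable $k\ge|\hat\eta|$ with spectrum in $[-1,1]$, for instance a multiple of the convolution of $\jb x^{-2}$ with a Fej\'er kernel. Set $\rho=m^2*(\de k(\de\,\cdot))$. Then $|P_{\le\de}b|^2\lesssim\rho$, $\|\rho\|_{L^1}\lesssim1$, $\supp\hat\rho\subset[-\de,\de]$ and $\|\hat\rho\|_{L^1}\lesssim\de$.

Let $a(x)=\int_{-\infty}^x\rho$. On the Fourier side, $[L,a]$ has the kernel
\begin{equation}\label{ker}
-\frac1{2\pi}\hat\rho(\xi-\xi')\frac{p(\xi)-p(\xi')}{\xi-\xi'} .
\end{equation}
On functions of frequency $N$ it thus has norm $O(\de N^\al)$. On such functions, the increments of $t\mapsto e^{tL}ae^{-tL}$ over a time $h$ therefore have norm $\lesssim\min(1,h\de N^\al)$. Hence
\begin{equation}\label{mult}
X(aV)\lesssim X(V)+(\de N^\al)^{\frac12}E(V)\quad\text{if $V$ has frequency $N$.}
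\end{equation}

Let $q$ be a real even Fourier multiplier, equal to $N^\al/p'(\xi)$ on the spectrum of $W$, with $|q|+N|q'|\lesssim1$. Since $L$ is skew-adjoint,
\begin{align*}
\frac d{dt}\langle aW,qW\rangle={}&\langle[L,a]W,qW\rangle+\big\langle([b\pa_x,qa]+b_xqa)W,W\big\rangle\\
&+\langle g,aqW+qaW\rangle .
\end{align*}
The difference quotient in \eqref{ker} is $p'(\xi)(1+O(\de/N))$. So the first term equals $-N^\al\int\rho W^2dx+O(N^{\al-1}\de^2E(W)^2)$. The second term is $O(E(W)^2)$, because $[b\pa_x,qa]=[b,q]\pa_xa+qb\rho$ and $\|[b,q]\|_{L^2\to L^2}\lesssim N^{-1}$. Integrating over $I$ and using \eqref{mult}, we get
$$\iint\rho W^2\lesssim(N^{-\al}+N^{-1}\de^2)E(W)^2+X'(g)\big(N^{-\al}X(W)+\de^{\frac12}N^{-\frac\al2}E(W)\big).$$
The lemma follows since $\al\ge\frac54$.
\end{proof}

\section{A priori estimates on solutions}\label{S4}

\subsection{The initial bounds}
Let $u$ be a solution on $I$ and $F=\frac12 1_Iu^2$. Then $\|F\|_{L^\infty_tL^1_x}\lesssim1$ and $(\pa_t+L)u_N=-\pa_xF_N$ on $I$. By Bernstein's inequality,
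\begin{equation}\label{triv}
\|(\pa_t+L)u_N\|_{L^\infty_IL^2}\lesssim N^{\frac32}.
\end{equation}
In particular $X(u_N)\lesssim1$ for $N\lesssim1$. The next lemma is a form of the short-time estimates in \cite[Section 3]{MZ}.

\begin{lemm}\label{first}
For $N\gg1$ we have $X(u_N)\lesssim1+N^{\frac{5-\al}6}$.
\end{lemm}
\begin{proof}
Expanding the square of the norm and using \eqref{disp}, we get for all $t$ and $0<h\le1$
\begin{equation}\label{hold}
\Big\|\int_t^{t+h}F_N^\sharp\Big\|_{L^2_x}\lesssim N^{\frac{1-\al}4}h^{\frac34}.
\end{equation}
The left side vanishes for $|t|>1$. So \eqref{incr} gives
\[\om(u_N,h)\lesssim h^{\frac12}+\min(1,N^{\frac{5-\al}4}h^{\frac34})\lesssim h^{\frac12}\big(1+N^{\frac{5-\al}6}\big).\qedhere\]
\end{proof}

At the endpoint we need a bound that is square summable in $N$.

\begin{lemm}\label{endp}
Let $L=-D_x^{5/4}\pa_x$. For $N\gg1$, $u_N$ satisfies \eqref{star} with $d=d_N$, where $\sum_Nd_N^2\lesssim1$.
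\end{lemm}
\begin{proof}
For dyadic $\Lambda\ge1$ put
$$r_{N,\Lambda}^2=(N\Lambda)^{-\frac12}\iint_{|\tau-p(\xi)|\le\Lambda N^\al}|\widehat{F_N}|^2\,d\tau\,d\xi .$$
Plancherel's theorem and \eqref{hold} with $h=(\Lambda N^\al)^{-1}$ give $r_{N,\Lambda}\lesssim1$. For $N\gg\Lambda$ we change variables by $(\tau,\xi)=(p(\zeta),\zeta+\zeta')$. Then $|\zeta|\sim N$ and $|\zeta'|\le C\Lambda$, and so
$$\Lambda^{\frac12}\sum_{N\gg\Lambda}r_{N,\Lambda}^2\lesssim\int_{|\zeta|\ge\Lambda}|\zeta|^{\al-\frac12}\int_{|\zeta'|\le C\Lambda}|\hat F(p(\zeta),\zeta+\zeta')|^2\,d\zeta'\,d\zeta .$$
Take $\chi\in C_c^\infty(]-1,1[)$ with $|\hat\chi|\ge1$ on $[-C,C]$, and set $F^y=F\chi(\Lambda(x-y))$. By Plancherel's theorem in $y$, the inner integral is $\lesssim\Lambda^2\int|\widehat{F^y}(p(\zeta),\zeta)|^2dy$. By \eqref{dual} in the Appendix, the right side is therefore
$$\lesssim\Lambda^{\frac32}\int\|F^y\|_{L^2_tL^1_x}^2\,dy\lesssim\Lambda^{\frac12}\|F\|_{L^2_tL^1_x}^2 .$$
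Thus $\sum_Nr_{N,\Lambda}^2\lesssim\log(2\Lambda)$, and $r_N^2:=\sum_\Lambda\Lambda^{-1/6}r_{N,\Lambda}^2$ is summable in $N$. For $h\le N^{-\al}$, \eqref{incr} yields
\begin{align*}
\om(u_N,h)^2&\lesssim h+N^2\iint\min\big(h,|\tau-p(\xi)|^{-1}\big)^2|\widehat{F_N}|^2\\
&\lesssim h+N^{\frac52-2\al}r_N^2\sum_{\Lambda\ge(hN^\al)^{-1}}\Lambda^{-\frac43}\lesssim h+r_N^2(hN^\al)^{\frac43}.
\end{align*}
Since $\om(u_N,h)\le2\|u_N\|_2$ for all $h$, we can take $d_N=r_N+\|u_N\|_2$.
\end{proof}

\subsection{A self-improving estimate}
We treat solutions and differences together. Let $u,v$ be solutions on $I$ with $u(0)=v(0)$, and consider the two settings
$$\text{(S)}\quad s=0,\ z=\tfrac u2,\ w=u;\qquad\qquad\text{(D)}\quad s=-\tfrac12,\ z=\tfrac{u+v}2,\ w=u-v .$$
In both, $(\pa_t+L)w=-\pa_x(zw)$. Set
$$\cE=\sup_{N\in2^\Z}N^sE(w_N),\qquad\cX_\be=\cE+\sup_{N\in2^\Z}N^s\jb N^{-\be}X(w_N),$$
and fix $\be_0=\frac{37}{100}$ and $\kappa=\frac1{400}$.

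\begin{prop}\label{self}
In setting {\rm(S)} let $\be_0\le\be<\frac58$, or let $\be=\frac58$ and $\al=\frac54$. In setting {\rm(D)} let $\be=\be_0$. Assume that $X(z_N)\lesssim\jb N^\be$ for all $N$ and that $\cX_\be<\infty$. Then
$$N^sX(w_N)\lesssim N^{\be-\kappa}\cX_\be\qquad\text{for }N\gg1 .$$
\end{prop}
\begin{proof}
Write $\cX=\cX_\be$ and $\gamma=\max\big(\frac3{16}+\frac\be4,\frac{5\be}4-\frac3{16}\big)$. On $[\be_0,\frac58]$ we have
\begin{equation}\label{gam}
\max\big(\be-\tfrac14,\,2\be-\tfrac34\big)\le\gamma\le\be-\tfrac1{32}.
\end{equation}

\emph{Step 1: dyadic interactions.} We estimate $\cN=N^sX'\big(\pa_xP_N(z_{N_1}w_{N_2})\big)$. It suffices to bound $N^{1+s}|\iint z_{N_1}w_{N_2}\varphi|$ for $\varphi$ of frequency $N$ with $X(\varphi)\lesssim1$. In (i)--(iii) we assume $N\gg1$.

(i) \emph{Low-high: $N^{-1/2}\le N_1=K\ll N$.} Since $w$ vanishes outside $I$, we may replace $z$ by the extension $z^*(t)=\eta(t)e^{-tL}z^\sharp(\mu(t))$, where $\mu(t)$ is the point of $I$ closest to $t$. Then $E(z_K^*)\lesssim1$ and $X(z_K^*)\lesssim\jb K^\be$. By \eqref{triv}, $\om(z_K^*,h)\lesssim h\jb K^{3/2}$. So for $v_1=z_K^*$ we have $H_1\lesssim\jb K^{3/2}(KN^\al)^{-1}\lesssim N^{-3/4}$, and \eqref{tri2} gives
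\begin{equation}\label{lh}
\cN\lesssim\big(N^{\frac3{16}+\frac\be4}+K^{-\frac12}\jb K^\be N^{\be-\frac14+}\big)\cX .
\end{equation}
By \eqref{gam}, the sum over $1<K\ll N$ is $\lesssim N^{\gamma+}\cX$.

(ii) \emph{High-low: $N_2=K\ll N$.} In setting (S) these terms coincide with the low-high ones. In setting (D), \eqref{tri2} with $v_1=w_K$ gives
$$\cN\lesssim\big(N^{\frac{5\be}4-\frac3{16}}+N^{2\be-\frac34+}\big)\cX,$$
and \eqref{bern} gives $\cN\lesssim KN^{1/2}\cX$. We use the second bound for $K\le N^{-1}$. The sum over all $K\ll N$ is then $\lesssim N^{\gamma+}\cX$.

(iii) \emph{Comparable frequencies: $N_1\sim N_2\sim N$.} By \eqref{tri1}, $\cN\lesssim N^{\frac{5\be}4-\frac3{16}}\cX$.

(iv) \emph{High-high: $N_1\sim N_2\sim M\gg\jb N$, for any $N>0$.} By \eqref{tri2} with $v_1=\varphi$,
\begin{equation}\label{hh}
\cN\lesssim(N/M)^{\frac12+s}\big(M^{\frac\be2-\frac3{16}}+M^{2\be-\frac34+}\big)\cX .
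\end{equation}
In particular, in both settings,
\begin{equation}\label{hh0}
\cN\lesssim M^{-\kappa}\cX\qquad\text{if }\be=\be_0 .
\end{equation}
In setting (S), \eqref{hh} is summable in $M$ when $\be<\frac58$. For $\be=\frac58$ we use Lemma \ref{endp} and the last assertion of Lemma \ref{ltri}. They replace the second term in \eqref{hh} by $N^{1/2}(d_{N_1}+d_{N_2}+M^{-1/2})^2$, whose sum is $\lesssim N^{1/2}=N^{2\be-3/4}$. (In setting (S) the hypothesis gives $\cX\lesssim1$. There we only use the conclusion $X(u_N)\lesssim N^{\be-\kappa}$, and $\cX$ is to be read as this upper bound.) So for $N\gg1$ the sum over $M$ is always $\lesssim N^{\gamma+}\cX$.

\emph{Step 2: the transport term.} Let $b=2P_{\le1}z$ in setting (S) and $b=P_{\le1}z$ in setting (D). The interactions that were not summed in Step 1 add up to $\pa_xP_N(bw)$. By the usual commutator estimate, $N^s\|\pa_xP_N(bw)-b\pa_xw_N\|_2\lesssim\cE$. Hence
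$$(\pa_t+L+b\pa_x)w_N=g_N,\qquad N^sX'(g_N)\lesssim N^{\gamma+}\cX .$$
Differentiating, we see that $W=N^{-1}\pa_xw_N$ solves an equation of the same form, with the same bound on the source. Let $\de\sim N^{-3/8}$ and $f=(P_{\le\de}b)\pa_xw_N$. Lemma \ref{lsm} gives
$$N^s\|f\|_2\lesssim N^{\frac38+\frac12(\gamma+\max(\be,\frac7{16}))+}\cX .$$
The estimate \eqref{lh} applies equally to $(P_Kb)\pa_xw_N$. Summing it over $\de<K\lesssim1$, and using $\be\ge\frac13$, we get
$$N^sX'\big((b-P_{\le\de}b)\pa_xw_N\big)\lesssim N^{\be-\frac1{16}+}\cX .$$
Now \eqref{duh1} and \eqref{gam} give $N^sX(w_N)\lesssim(N^{\be-\frac1{32}+}+N^{\nu+})\cX$, where
$$\nu=\frac3{16}+\frac{\gamma+\max(\be,\frac7{16})}4=\max\Big(\frac{11}{32}+\frac\be{16},\ \frac14+\frac{5\be}{16},\ \frac9{64}+\frac{9\be}{16}\Big).$$
The difference $\be-\nu$ increases with $\be$, and it equals $\frac1{320}>\kappa$ at $\be=\be_0$.
\end{proof}

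\begin{prop}\label{apr}
Every solution on $I$ satisfies $X(u_N)\lesssim\jb N^{\be_0}$ for all $N$.
\end{prop}
\begin{proof}
By Lemma \ref{first}, $X(u_N)\lesssim\jb N^\be$ with $\be=\max(\frac{5-\al}6,\be_0)$. This value is allowed in Proposition \ref{self}, which replaces $\be$ by $\max(\be-\kappa,\be_0)$. We reach $\be_0$ after finitely many steps.
\end{proof}

\section{Estimates on the difference of two solutions}\label{S5}

From now on $\be=\be_0$ and $\cX=\cX_{\be_0}$. By Proposition \ref{apr}, $X(z_N)\lesssim\jb N^{\be_0}$ in both settings, and $\cX\lesssim1$ in setting (S).

\begin{prop}\label{XE}
In setting {\rm(D)} we have $\cX\lesssim\cE<\infty$.
\end{prop}
\begin{proof}
Since $w(0)=0$, \eqref{triv} gives $X(w_N)\lesssim N^{3/2}$. Together with Proposition \ref{apr}, this shows $\cX<\infty$. Let $N_0$ be large. For $N>N_0$ we apply Proposition \ref{self}. For $N\le N_0$ we use \eqref{duh1} with $f=0$. By \eqref{hh0}, the interactions with $N_1\sim N_2\gg N_0$ contribute $O(N_0^{-\kappa}\cX)$. By Bernstein's inequality the others contribute
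$$\lesssim N^{\frac12}\sum_{N_1,N_2\lesssim N_0}(N_1N_2)^{\frac12}\cE\lesssim N_0^{\frac32}\cE .$$
Thus $\cX\lesssim N_0^{3/2}\cE+N_0^{-\kappa}\cX$, and we absorb the last term.
\end{proof}

At the highest modulations there is no loss of derivatives at all.

\begin{lemm}\label{top}
In both settings, $N^s\|Q_{>R}w_N\|_2\lesssim R^{-\frac12}\cX$ for all $N>0$ and $R\gtrsim N^{1+\al}$.
\end{lemm}
\begin{proof}
For $N\lesssim1$ this follows from \eqref{high}. For $N\gg1$ write $-\pa_xP_N(zw)=f+g$, where $g$ collects the high-high interactions. By \eqref{hh0}, $N^sX'(g)\lesssim\cX$. Since $\be_0<\frac38$, \eqref{L4} and Bernstein's inequality give
$$\|z_K\|_4\lesssim\min(K^{\frac14},K^{\frac1{16}}),\qquad\|w_K\|_4\lesssim K^{-s}\min(K^{\frac14},K^{\frac1{16}})\cX .$$
Only frequencies $\lesssim N$ occur in $f$, so $N^s\|f\|_2\lesssim N^{9/8}\cX\lesssim R^{1/2}\cX$. We conclude by \eqref{duh2}.
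\end{proof}

\begin{prop}\label{ener}
In setting {\rm(D)}, for every large $N_0$,
$$\cE^2\lesssim\big(N_0^{-\kappa/2}+TN_0^{3/2}\big)\cE^2 .$$
\end{prop}
\begin{proof}
Call a function $V$ of frequency $M$ \emph{normalized} if $E(V)\lesssim1$, $X(V)\lesssim\jb M^{\be_0}$, and $\|Q_{>R}V\|_2\lesssim R^{-1/2}$ for $R\gtrsim M^{1+\al}$. This property is preserved by bounded multipliers in $x$. By Proposition \ref{apr} and Lemma \ref{top}, $u_M$ and $v_M$ are normalized, hence so are $z_M$ and $w_M$. We may assume $\cE>0$. Then $\cE^{-1}M^{-1/2}w_M$ is normalized as well, by Proposition \ref{XE} and Lemma \ref{top}.

Take three normalized functions supported in $I\times\R$, with frequencies $K$, $N$, $N$, where $K\lesssim N$. If $N\gg1$, Lemma \ref{ltri} gives
\begin{equation}\label{norm}
J\lesssim K^{-\frac12}\big(N^{\frac{\be_0}2-\frac{11}{16}}+N^{2\be_0-\frac54+}\big)\lesssim(KN)^{-\frac12}N^{-\kappa}.
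\end{equation}
In all cases $J\lesssim TK^{1/2}$, by \eqref{bern}.

Duhamel's formula gives $|\hat w(t,\xi)|\lesssim|\xi|$. Let $m_n$ be the multiplier $|\xi|^{-1}\eta(\xi/n)$. The equation for $w$ yields
$$\langle m_nw(T),w(T)\rangle=2\sum_{N_1,N_2,N_3}\iint z_{N_1}w_{N_2}\,\pa_xm_nw_{N_3}.$$
The multipliers $\pa_xm_n$ are uniformly bounded. So the terms are $\lesssim\min(K^{1/2},(KN)^{-1/2})$ uniformly in $n$, where $K$ and $N$ are the smallest and the largest frequency. This bound is summable, and we may let $n\to\infty$ term by term. Let $w^\pm$ be the parts of $w$ with $\pm\xi>0$. In the limit $\pa_xm_nw$ becomes $i(w^+-w^-)$, and the products $w^+w^-$ cancel when we exchange $N_2$ and $N_3$. Therefore
$$\|w(T)\|_{\dot H^{-1/2}}^2\lesssim\sum_{N_1,N_2,N_3}\Big|\iint z_{N_1}w^+_{N_2}w^+_{N_3}\Big| .$$
A term vanishes unless $N_1\sim N:=\max(N_2,N_3)$. With $K=\min(N_2,N_3)$, it is $\lesssim TKN^{1/2}\cE^2$. If $N\gg1$ it is also $\lesssim N^{-\kappa}\cE^2$, by \eqref{norm}. We use the second bound when $N>N_0$ and $K\ge N^{-1}$, and the first one otherwise. This gives
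$$\|w(T)\|^2_{\dot H^{-1/2}}\lesssim\big(N_0^{-\kappa/2}+TN_0^{3/2}\big)\cE^2 .$$
The same argument on $[0,t]$ gives this bound for $w(t)$, $t\in I$. Finally $\cE\lesssim\sup_{t\in I}\|w(t)\|_{\dot H^{-1/2}}$.
\end{proof}

\section{Unconditional well-posedness in $L^2(\R)$ for $\al\ge\frac54$}\label{S6}

\subsection{Unconditional uniqueness}
In Proposition \ref{ener} we choose $N_0$ large and then $T$ small. This gives $u=v$ on $[0,T]$, where $T$ depends only on $p$ and on bounds for the $L^\infty_tL^2_x$ norms of $u$ and $v$. Iteration gives uniqueness for positive times. The symmetry $(t,x)\mapsto(-t,-x)$ gives it for negative times.

For $L=-D_x^{5/4}\pa_x$, global existence in $C(\R;L^2)$, conservation of the norm and continuity of the flow map are the main theorem of \cite{HIKK}. (The sign of $L$ is changed by $u\mapsto-u(t,-x)$.) So in the rest of this section we assume $\al>\frac54$.

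\subsection{Global existence}
Let $\Pi_n$ be the sharp projection on $|\xi|\le n$. The problem
$$\pa_tu^n+Lu^n+\tfrac12\Pi_n\pa_x\big((u^n)^2\big)=0,\qquad u^n(0)=\Pi_nu_0,$$
is an ordinary differential equation in $\Pi_nL^2$. It conserves the norm, so its solution is global. The proof of Lemma \ref{first} applies to $u^n$ on every unit time interval $I$, uniformly in $n$. If $\chi(t,x)$ is a Schwartz function with compact spatial spectrum, \eqref{bil} then gives, for large $N$,
$$\|\chi P_Nu^n\|_{L^2(I\times\R)}\lesssim N^{-\frac\al2+}\big(1+N^{\frac{5-\al}6}\big).$$
This is summable in $N$. For fixed $N$, the functions $P_{\le N}u^n$ are uniformly bounded and uniformly Lipschitz in $(t,x)$. Hence a subsequence of $u^n$ converges in $L^2_{loc}(\R^2)$, and weakly in $L^2(\R)$ locally uniformly in time. The limit $u$ is a global solution, and $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$ for all $t\in\R$.

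\subsection{Conservation of the norm and continuity}
Apply the same construction to the datum $u(t_0)$. By uniqueness it produces $u(t_0+\cdot)$, so that $\|u_0\|_{L^2}\le\|u(t_0)\|_{L^2}$. The norm is therefore constant, and weak continuity gives $u\in C(\R;L^2)$.

Let $u_0^k\to u_0$ in $L^2$, and let $u^k$ be the corresponding solutions. By the compactness argument above and uniqueness, $u^k(t_k)\rightharpoonup u(t)$ whenever $t_k\to t$. The norms converge too, so the convergence is strong. Hence $u^k\to u$ in $C([-T,T];L^2)$. Theorem \ref{th1} is proved. \qed

\section{Non-uniqueness in $L^2(\R)$ for $0<\al<\frac54$}\label{S7}

In this section $p(\xi)=\xi|\xi|^\al$ with $0<\al<\frac54$. We write $C_TB$ for $C([0,T];B)$.

\subsection{Subsolutions}
\begin{defi}
A subsolution is a pair $(u,\cR)\in C_TL^2\times C_TL^1$ of real continuous functions on $[0,T]\times\R$ such that
\begin{equation}\label{sub}
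\pa_tu+Lu+\pa_x\big(\tfrac12u^2+\cR\big)=0
\end{equation}
in the sense of distributions, $\cR(0)=0$, and $\inf_{t\ge t_0,\,x\in\R}\jb x^2\cR(t,x)>0$ for every $t_0\in\,]0,T]$.
\end{defi}

\begin{prop}\label{step}
Let $(u,\cR)$ be a subsolution, $r=\|\cR\|_{C_TL^1}$ and $\ep>0$. There is a subsolution $(\tilde u,\tilde\cR)$ with $\tilde u(0)=u(0)$ and
$$\|\tilde\cR\|_{C_TL^1}\le\tfrac r2,\qquad\|\tilde u-u\|_{C_TL^2}\le3\sqrt r,\qquad\|\tilde u-u\|_{C_TH^{-1}}\le\ep .$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $\cR=t\jb x^{-2}$. The classical energy method gives $T>0$ and a solution $u\in C_TH^2$ of \eqref{sub} with $u(0)=u_0$. Then $(u,\cR)$ is a subsolution. Apply Proposition \ref{step} repeatedly, with $2^{-n}\ep$ at the $n$-th step. The first components converge in $C_TL^2$ and the second ones tend to $0$ in $C_TL^1$. The limit solves \eqref{eq} and lies within $\ep$ of $u$ in $C_TH^{-1}$. Thus $u$ is in the $C_TH^{-1}$-closure of the set of solutions in $C_TL^2$ with datum $u_0$. It is not in this set, since $\pa_x\cR\not\equiv0$. So the set is infinite.
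\end{proof}

\subsection{Proof of Proposition \ref{step}}
We take $\tilde u=u+\pa_x\Phi$, with a real $\Phi\in C_c^\infty(]0,T]\times\R)$. Then \eqref{sub} holds for $\tilde u$ and
\begin{equation}\label{newR}
\tilde\cR=\cR-(\pa_t+L)\Phi-u\,\pa_x\Phi-\tfrac12(\pa_x\Phi)^2 .
\end{equation}
Away from the origin the kernel of $L$ is $O(|x|^{-2-\al})$. So $\tilde\cR$ is continuous, belongs to $C_TL^1$ and equals $\cR$ for small $t$.

\emph{Step 1: amplitudes and profiles.} The function $\cR$ is continuous and positive for $t>0$, it belongs to $C_TL^1$, and $\cR(0)=0$. We can therefore choose real $a,b\in C_c^\infty(]0,T]\times\R)$ with
$$a^2\le\tfrac34\cR,\qquad\|\cR-a^2\|_{C_TL^1}\le\tfrac r3,\qquad0\le b\le\tfrac18\cR,\qquad b>0\text{ on }\supp a .$$
Let $t_0>0$ be such that $a$ and $b$ vanish for $t\le t_0$. Since $0<\al<\frac54$, there is $\mu$ with
\begin{equation}\label{mu}
\max(0,2\al-2)<\mu<\min\Big(\frac12,\frac\al{1+\al}\Big).
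\end{equation}
Let $M$ be large, $\de=M^{-\mu}$ and $c=p'(M)\sim M^\al$. Fix $G_0,H_0\in C_c^\infty(]-\frac12,\frac12[)$ real, with $\int G_0^2=\int H_0=1$, $H_0\ge0$, and $H_0>0$ on $\supp G_0$. Define the $1$-periodic functions
$$G(y)=\de^{-\frac12}\sum_{n\in\Z}G_0\Big(\frac{y-n}\de\Big),\qquad H(y)=\de^{-1}\sum_{n\in\Z}H_0\Big(\frac{y-n}\de\Big).$$
The functions $\Gamma_1(y)=\int_0^y(G^2-1)$ and $\Gamma_2(y)=\int_0^y(H-1)$ are periodic and bounded by $1$. From now on $G,H,\Gamma_1,\Gamma_2$ are evaluated at $y=\sigma(x+ct)$. Integrating by parts, we can fix $\sigma$, independently of $M$, so large that
\begin{equation}\label{sig}
\Big|\int a^2(G^2-1)\,dx\Big|+\Big|\int b(H-1)\,dx\Big|\le\frac r{10}\qquad\text{for all }t .
\end{equation}
Below, constants may depend on everything except $M$, and $o(\cdot)$ is uniform in $(t,x)$ as $M\to\infty$.

Put $\theta=Mx+p(M)t$ and $\Phi=\Phi_0+\Phi_1+\Phi_2$, where
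$$\Phi_0=-\frac{a^2\Gamma_1+b\Gamma_2}{c\sigma},\qquad\Phi_1=\frac{2aG}M\sin\theta,\qquad\Phi_2=\frac{a^2G^2}{p(2M)-2p(M)}\sin2\theta .$$
Note that $p(2M)-2p(M)\sim M^{1+\al}$. By \eqref{mu}, $M^{-1}\de^{-3/2}$ and $M^{-\al}\de^{-1}$ tend to $0$. Hence
\begin{equation}\label{dPhi}
\Phi=o(1),\qquad\pa_x\Phi=2aG\cos\theta+o(1),
\end{equation}
with supports in a fixed compact set. Together with \eqref{sig}, this proves the two bounds on $\tilde u-u$ for large $M$.

\emph{Step 2: the new defect.} Write $f\approx g$ if $|f-g|\le o(1)(1+bH)$. On $\supp a\cap\supp G$ we have $bH\gtrsim\de^{-1}$. So a term which is $o(\de^{-1})$ and is supported in this set is $\approx0$. As $u$ is locally bounded and $aG=O(\de^{-1/2})$, \eqref{dPhi} gives
\begin{equation}\label{e1}
u\,\pa_x\Phi\approx0,\qquad\tfrac12(\pa_x\Phi)^2\approx a^2G^2(1+\cos2\theta).
\end{equation}

For $\lambda\in\{M,2M\}$ and all $\xi\in\R$ we have
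$$\big|p(\lambda+\xi)-p(\lambda)-p'(\lambda)\xi-\tfrac12p''(\lambda)\xi^2\big|\lesssim M^{\al-2}|\xi|^3 .$$
Indeed, this is Taylor's formula for $|\xi|\le M/2$, and otherwise it holds term by term. Suppose that $\|\pa_x^kF\|_{L^1_x}\lesssim A\de^{1-k}$ for $0\le k\le5$. Then $\int|\xi|^3|\hat F|\,d\xi\lesssim A\de^{-3}$, and so
\begin{equation}\label{exp}
e^{-i\lambda x}L(Fe^{i\lambda x})=-ip(\lambda)F-p'(\lambda)F_x+\tfrac i2p''(\lambda)F_{xx}+O(AM^{\al-2}\de^{-3}).
\end{equation}

For $\Phi_1$ we take $\lambda=M$, $F=2aG/M$ and $A=M^{-1}\de^{-1/2}$. Since $(\pa_t-c\pa_x)G=0$,
$$e^{-i\theta}(\pa_t+L)(Fe^{i\theta})=\frac2M(a_t-ca_x)G+\frac i2p''(M)F_{xx}+O(M^{\al-3}\de^{-\frac72}).$$
Because $\mu<\frac12$, the remainder is $O(M^{\al-5/4})=o(1)$, and the first two terms are $O(M^{\al-1}\de^{-1/2})$. This is $o(\de^{-1})$ because $\mu>2\al-2$. Taking imaginary parts, we find
\begin{equation}\label{e2}
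(\pa_t+L)\Phi_1\approx0 .
\end{equation}

For $\Phi_2$ we take $\lambda=2M$, $F=a^2G^2/(p(2M)-2p(M))$ and $A=M^{-1-\al}\de^{-1}$. The terms containing $F_t$, $F_x$ or $F_{xx}$, and the remainder in \eqref{exp}, are all $O(M^{-1}\de^{-2})=o(1)$. Hence
\begin{equation}\label{e3}
(\pa_t+L)\Phi_2\approx-a^2G^2\cos2\theta .
\end{equation}

Finally $\Phi_0=O(M^{-\al})$ and $\pa_x^3\Phi_0=O(M^{-\al}\de^{-3})$. By interpolation, $L\Phi_0=O(M^{-\al}\de^{-1-\al})$, which is $o(1)$ by \eqref{mu}. Thus
\begin{equation}\label{e4}
(\pa_t+L)\Phi_0\approx-a^2(G^2-1)-b(H-1).
\end{equation}
Inserting \eqref{e1} and \eqref{e2}--\eqref{e4} in \eqref{newR}, we obtain
$$\tilde\cR=\cR-a^2-b+bH+e,\qquad e\approx0 .$$

\emph{Step 3: positivity and size.} The error $e$ vanishes for $t\le t_0$. For $x$ outside a fixed large interval it equals $-L\Phi$, which is $o(1)\jb x^{-2}$ by \eqref{dPhi} and the decay of the kernel. Therefore
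$$|e|\le o(1)\big(\jb x^{-2}1_{t\ge t_0}+bH\big)\le o(1)(\cR+bH).$$
Since $\cR-a^2-b\ge\cR/8$, we get $\tilde\cR\ge\cR/16$ for large $M$. So $(\tilde u,\tilde\cR)$ is a subsolution. By \eqref{sig},
$$\|\tilde\cR(t)\|_{L^1}=\int\tilde\cR(t)\,dx\le\frac r3+\frac r{10}+o(1)\le\frac r2 .$$
This proves Proposition \ref{step}. \qed

\section{Appendix: an endpoint maximal inequality}

Here $p(\xi)=\xi|\xi|^\al$ with $\al>0$.

\begin{prop}\label{max}
If $\hat\varphi$ is supported in $\{|\xi|\ge1\}$, then
$$\Big\|\sup_{|x|\le1}|e^{-tL}\varphi(x)|\Big\|_{L^2_t(\R)}\lesssim\big\|D_x^{\frac{1-2\al}4}\varphi\big\|_{L^2}.$$
\end{prop}

By duality, translation and scaling, this implies the bound used in Lemma \ref{endp}:
\begin{equation}\label{dual}
\int_{|\zeta|\ge\Lambda}|\zeta|^{\al-\frac12}|\hat F(p(\zeta),\zeta)|^2\,d\zeta\lesssim\Lambda^{-\frac12}\|F\|_{L^2_tL^1_x}^2
\end{equation}
whenever $F$ is supported in a strip $|x-y|\le\Lambda^{-1}$.

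After exchanging $t$ and $x$, Proposition \ref{max} is the maximal estimate for $e^{it|D|^a}$, $a=\frac1{1+\al}$, in $H^s$ with $s=\frac a4$. The range $s>\frac a4$ goes back to Walther \cite{Wa}. To reach the endpoint we use the following result.

For $g\in L^2([1,2])$ let $\Ext g(z)=\int_1^2e^{iz\cdot(\zeta,p(\zeta))}g(\zeta)\,d\zeta$, $z\in\R^2$. Divide $[1,2]$ into $K$ equal intervals $\theta$ and put $g_\theta=1_\theta g$. For an integer $A\le K$, let $\Br_Ag(z)$ be the $A$-th largest of the numbers $|\Ext g_\theta(z)|$.

\begin{theo}[{\cite[Theorem 1.3 and Proposition 2.2]{Wu}}]\label{thWu}
Let $0<\ep<10^{-3}$, $K\le R^{\ep^4}$, $0<\ep'<\log K/\log R$ and $A\ge R^{\ep'}$. Let $Y\subset B(0,R)$ be a union of unit balls, of which $O(\rho)$ meet any given ball of radius $\rho\ge1$. Then
$$\|\Br_Ag\|_{L^2(Y)}\le C_{\ep,\ep'}R^\ep|Y|^{\frac29}\|g\|_{L^2}.$$
\end{theo}

\begin{proof}[Proof of Proposition \ref{max}]
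It suffices to treat positive frequencies. Fix a measurable function $x:\R\to[-1,1]$, and for dyadic $N\ge1$ set
$$T_Ng(t)=N^{\frac{2\al-1}4}\int_N^{2N}e^{i(x(t)\xi+tp(\xi))}g(\xi)\,d\xi .$$
We must bound finite sums $\sum_NT_N$ on $L^2$, uniformly in $x(\cdot)$. In the variable $s=N^\al t$, with $y(s)=x(t)$, the operator $T_N$ is unitarily equivalent to
$$Sg(s)=N^{\frac14}\Ext g(Ny(s),Ns).$$
We call the intervals $j\le s<j+1$, $j\in\Z$, the $N$-blocks. Below $c$ denotes small positive constants.

\emph{Step 1: kernel bounds.} Let $\theta\subset[1,2]$ be an interval of length $\ell$. Let $\chi_\theta\ge1_\theta$ be a smooth bump adapted to $\theta$ and supported within $\ell/2$ of it. For $\Omega\subset\R$, $\|1_\Omega S1_\theta\|^2$ is at most the norm on $L^2(\Omega)$ of the operator with kernel $k_\theta(s-s',y(s)-y(s'))$, where
$$k_\theta(s,y)=N^{\frac12}\int e^{iN(y\zeta+sp(\zeta))}\chi_\theta(\zeta)\,d\zeta .$$
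Van der Corput's lemma gives $|k_\theta|\lesssim|s|^{-1/2}$. Two integrations by parts give
\begin{equation}\label{ns}
|k_\theta(s,y)|\lesssim N^{\frac12}(N\ell d)^{-2}\quad\text{if }|y+sp'(\zeta)|\ge d\gtrsim\ell|s|\text{ on }\supp\chi_\theta .
\end{equation}
If $\ell\ge N^{-1/8}$, it follows that $|k_\theta|\lesssim N^{-1}s^{-2}$ for $|s|\ge C_0$ and $|y|\le2$. Taking $\theta=[1,2]$, we deduce that $\|T_N\|\lesssim1$ and that
\begin{equation}\label{loc}
\|1_\Omega S\|^2\lesssim N^{-1}+\sup_{N\text{-blocks }B}\|1_{\Omega\cap B}S\|^2 .
\end{equation}
We may now restrict to large $N$.

\emph{Step 2: a gain outside a few tubes.} Take $\ep=10^{-4}$, $K=\lfloor N^{\ep^4}\rfloor$, $\ell=1/K$ and $A=\lceil K^{1/32}\rceil$. Let $\zeta_\theta$ be the centre of $\theta$. An $N$-tube is a set of times of the form
$$\{s:\ |y(s)+p'(\zeta_\theta)s-y_0|\le C_1\ell\},\qquad y_0\in\R,$$
where $C_1$ is a large constant. In each $N$-block we remove tubes one after another, as long as some tube meets what remains of the block in measure at least $\ell^{1/4}$. This stops after at most $\ell^{-1/4}$ steps. Let $\Omega_N$ be the set of all removed times. We claim that
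\begin{equation}\label{A}
\|1_{\Omega_N^c}T_N\|\lesssim N^{-c}.
\end{equation}

By \eqref{loc} it suffices to work in one block, and after modulating $g$ we may assume that it is $[0,1[$. Pointwise,
\begin{equation}\label{bn}
|Sg(s)|\le A\Big(\sum_\theta|Sg_\theta(s)|^2\Big)^{\frac12}+KN^{\frac14}\Br_Ag(Ny(s),Ns).
\end{equation}
Fix $s$. By \eqref{ns}, for $|s-s'|\le C_0$ the kernel $k_\theta(s-s',y(s)-y(s'))$ is $O(N^{-1})$ unless $s'$ lies in one particular $N$-tube. The points $s'\in\Omega_N^c$ of this tube with $|s-s'|\le C_0$ form a set of measure $O(\ell^{1/4})$. Schur's test therefore gives $\|1_{\Omega_N^c}S1_\theta\|^2\lesssim\ell^{1/8}$. So the first term in \eqref{bn} has norm $\lesssim A\ell^{1/16}\|g\|_{L^2}\lesssim\ell^{1/32}\|g\|_{L^2}$ in $L^2(\Omega_N^c)$.

For the second term, let $z_n$ be a point where $\Br_Ag$ attains its maximum on $[-N,N]\times[n,n+1]$, for $0\le n<N$. The norm of this term in $L^2(0,1)$ is at most $KN^{-1/4}\|\Br_Ag(z_n)\|_{l^2_n}$. Schur's test with the kernel $\jb{n-n'}^{-1/2}$ gives
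$$\|\Ext f(z_n)\|_{l^2_n}\lesssim N^{\frac14}\|f\|_{L^2}\quad\text{for every }f .$$
For $h\in\R^2$ we have
$$|\Br_Ag(z_n+h)-\Br_Ag(z_n)|\le\max_\theta\big|\Ext\big((e^{ih\cdot(\zeta,p(\zeta))}-1)g_\theta\big)(z_n)\big| .$$
Bounding the maximum by the $l^2$ sum in $\theta$, we see that the right side has $l^2_n$ norm $\lesssim|h|N^{1/4}\|g\|_{L^2}$. We average over $|h|\le\rho:=N^{-1/72}$, and apply Theorem \ref{thWu} with $Y=\bigcup_nB(z_n,1)$, $R=4N$ and $\ep'=\ep^4/100$. This gives
$$N^{-\frac14}\|\Br_Ag(z_n)\|_{l^2_n}\lesssim\big(\rho+\rho^{-1}N^{\frac29-\frac14+\ep}\big)\|g\|_{L^2}\lesssim N^{-\frac1{72}+\ep}\|g\|_{L^2}.$$
Since $K\le N^{\ep^4}$, \eqref{A} follows.

\emph{Step 3: higher frequencies cross these tubes quickly.} We claim that, for a large constant $C_2$,
\begin{equation}\label{B}
\|1_{\Omega_N}T_M\|\lesssim N^{-c}\qquad\text{if }M\ge C_2N .
\end{equation}
We keep $\ell\sim N^{-\ep^4}$, but now use the variable $s=M^\al t$. If $s$ and $s'$ lie in the same $N$-tube, then
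$$|y(s)-y(s')|\le2C_1\ell+C(N/M)^\al|s-s'| .$$
By \eqref{ns}, applied at frequency $M$ to the interval $[1,2]$, the kernel is then $O(M^{-3/2}|s-s'|^{-2})$ for $|s-s'|\gg\ell$. It is always $O(|s-s'|^{-1/2})$. So $T_M$, restricted to one $N$-tube, has squared norm $O(\ell^{1/2})$. An $M$-block meets at most two $N$-blocks, so its intersection with $\Omega_N$ is covered by $2\ell^{-1/4}$ tubes. Now \eqref{loc} gives $\|1_{\Omega_N}T_M\|^2\lesssim\ell^{1/4}$, which proves \eqref{B}.

\emph{Step 4: summation.} We split the dyadic numbers into finitely many sequences $N_1<N_2<\cdots$ with $N_{k+1}\ge C_2N_k$, and consider one of them. By \eqref{A}, the sum $\sum_k1_{\Omega_{N_k}^c}T_{N_k}$ is bounded. For $n\ge0$, let $\Omega_{k,n}$ be the set of times in $\Omega_{N_k}$ which belong to exactly $n$ of the sets $\Omega_{N_j}$ with $j<k$. For fixed $n$, the sets $\Omega_{k,n}$ are pairwise disjoint. For $n\ge1$ we have $\Omega_{k,n}\subset\bigcup_{n\le j<k}\Omega_{N_j}$. So \eqref{B} gives $\|1_{\Omega_{k,n}}T_{N_k}\|\lesssim2^{-cn}$, and by Step 1 this also holds for $n=0$. Therefore
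\[\Big\|\sum_k1_{\Omega_{N_k}}T_{N_k}g\Big\|_{L^2}\lesssim\sum_{n\ge0}2^{-cn}\Big(\sum_k\|g\|_{L^2([N_k,2N_k])}^2\Big)^{\frac12}\lesssim\|g\|_{L^2}.\qedhere\]
\end{proof}

\end{document}
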